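\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title{Torsion in the symplectic mapping class groups of Weinstein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Weinstein domain of dimension at least four with torsion first Chern class, and let $\phi$ be a compactly supported symplectomorphism. We prove that if some iterate of $\phi$ has the Floer cohomology of the identity, then so does $\phi$. Hence the symplectic mapping class group of $M$ is torsion-free modulo the classes that Floer cohomology cannot see. In particular, a class which acts nontrivially on homology, or on the objects of the Fukaya category, has infinite order. We also show that the group itself can have torsion: every prime is the order of a symplectic mapping class of the cotangent bundle of some sphere.
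\end{abstract}

\maketitle

\section{Introduction}

Fixed point Floer cohomology, due to Floer \cite{Fl} and Dostoglou and Salamon \cite{DS}, is one of the main tools for deciding whether a symplectomorphism is isotopic to the identity. Holomorphic curves have been used to show that many particular mapping classes have infinite order. Examples include Dehn twists \cite{Se00}, braids \cite{KS}, many fibered twists \cite{Ul}, and products of positive Dehn twists \cite{BGZ}. Each of these arguments starts from a geometric description of the map.

Hendricks \cite{He} found a criterion that needs no such description. Using the localization theorem of Seidel and Smith \cite{SS}, she proved that $\dim \HF(\phi^2;\F_2)\geq \dim \HF(\phi;\F_2)$ when the tangent bundle is stably trivial and the polarization class of $\phi$ vanishes. Seidel \cite{Se15} removed those hypotheses, and Shelukhin and Zhao \cite{SZ} treated all primes; see \cite{BX,BLM} for recent extensions to closed manifolds and to Lagrangians. For mapping classes the outcome is that $\dim \HF(\phi;\F_p)>\dim H^*(M;\F_p)$ forces every $\phi^{p^k}$ to be nontrivial. This does not exclude order six, and it says nothing when $\HF(\phi)$ is small. The results of \cite{Po,AtS,BSWX} on Hamiltonian torsion address a different question, in which a power of the map is equal to the identity and not merely isotopic to it.

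The mapping class group of a surface with boundary is torsion-free \cite{FM}. Here we ask how much of that statement survives in higher dimensions.

Throughout, $(M,\lambda)$ is a connected Liouville domain of dimension $2n\geq 4$, with completion $\widehat M$, such that
\begin{equation}\label{eq:hyp}
H_1(M,\partial M;\Z)=0 \qquad\text{and}\qquad c_1(M)\text{ is torsion}.
\end{equation}
The first condition holds for every Weinstein domain of dimension at least four, since $H_1(M,\partial M)\cong H^{2n-1}(M)$. Both hold for cotangent bundles and for Milnor fibres of isolated hypersurface singularities. Let $\Gamma(M)$ be the group of compactly supported symplectomorphisms of $\widehat M$ modulo compactly supported symplectic isotopy. We use the same letter for a map and for its class.

A class $\phi$ has two graded Floer cohomology groups $\HF^*(\phi,\pm)$, according to the direction in which it is perturbed near infinity. Coefficients are in $\Z$ unless indicated. We call $\phi$ \emph{Floer trivial} if these groups agree with those of the identity, that is, if
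\[
\HF^*(\phi,+)\cong H^*(M)\qquad\text{and}\qquad \HF^*(\phi,-)\cong H^*(M,\partial M)
\]
as graded abelian groups.

\begin{theorem}\label{thm:main}
The Floer trivial classes form a normal subgroup $\Gamma_0(M)\subset\Gamma(M)$, and the quotient $\Gamma(M)/\Gamma_0(M)$ is torsion-free. In other words, if $\phi^m$ is Floer trivial for some $m\geq1$, then $\phi$ is Floer trivial.
\end{theorem}

Floer triviality is a much stronger condition than its definition suggests, and the theorem has consequences that do not mention fixed points. Recall that the \emph{variation} of $\phi$ is the map $\var(\phi)\colon H_*(M,\partial M)\to H_*(M)$ given by $[z]\mapsto[\phi(z)-z]$, for a representative supported in the interior of $M$.

\begin{corollary}\label{cor:finite}
Suppose that $\phi\in\Gamma(M)$ has finite order.
\begin{enumerate}
\item[(a)] $\HF^*(\phi,+;R)\cong H^*(M;R)$ for every commutative ring $R$.
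\item[(b)] $\phi$ acts trivially on $H^*(M;\Z)$. If $M$ is Weinstein, then $\var(\phi)=0$.
\item[(c)] On the cohomology level, $\phi$ acts on the wrapped Fukaya category over $\Z$ by a functor isomorphic to the identity. In particular $\phi(L)\cong L$ for every closed or conical exact Lagrangian brane $L$.
\end{enumerate}
\end{corollary}

By (a), any difference between $\HF^*(\phi,+)$ and $H^*(M)$, in either direction and in any characteristic, implies that \emph{all} positive powers of $\phi$ are nontrivial. Part (b) shows that the behaviour Seidel discovered for the four-dimensional Dehn twist is a general phenomenon.

\begin{corollary}
Let $M$ be Weinstein. If $\var(\phi)\neq0$ and $\phi^m$ is smoothly isotopic to the identity with compact support, where $m\geq 1$, then $\phi^m$ is a smoothly trivial element of infinite order in $\Gamma(M)$. Moreover, if $G$ is a group generated by elements of finite order, such as a Coxeter group or $SL_k(\Z)$, then every homomorphism $G\to\Gamma(M)$ induces the trivial action on $H_*(M;\Z)$.
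\end{corollary}

\begin{proof}
By Corollary \ref{cor:finite}(b), a class with nonzero variation has infinite order. For the second claim, note that $\phi_*-\id$ factors through $\var(\phi)$.
\end{proof}

Our second theorem shows that one cannot avoid dividing by $\Gamma_0(M)$.

\begin{theorem}\label{thm:examples}
The group $\Gamma(T^*S^8)$ contains an element of order two. For every odd prime $p$, the group $\Gamma(T^*S^{2p^2-6})$ contains an element of order $p$.
\end{theorem}

These elements come from reparametrized Dehn twists, which Dimitroglou Rizell and Evans \cite{DE} showed to differ from the standard twist. What we add is that the difference has finite order. We know of no earlier example of torsion in $\Gamma(M)$ for a Weinstein domain.

There are two ingredients in the proof of Theorem \ref{thm:main}. The first expresses Floer triviality through the pair-of-pants product. We say that $\phi$ is \emph{$R$-trivial} if there are $e\in \HF^0(\phi,+;R)$ and $e'\in \HF^0(\phi^{-1},+;R)$ with $ee'=e'e=1\in H^0(M;R)$. We then call $e$ invertible.

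\begin{proposition}\label{prop:unit}
The following are equivalent: $\phi$ is Floer trivial; $\phi$ is $\Z$-trivial; $\phi$ is $\F_\ell$-trivial for every prime $\ell$.
\end{proposition}

The second is the localization theorem. Let $\Lambda_p=\F_p[[u]]\oplus\theta\,\F_p[[u]]$ be the completed cohomology ring of $\Z/p$, with $|u|=2$ and $|\theta|=1$ (and $\theta^2=u$ if $p=2$). A superscript $I$ denotes Floer cohomology in the action window $I$.

\begin{theorem}[{Seidel \cite{Se15}; Shelukhin--Zhao \cite[Theorem 1]{SZ}}]\label{thm:loc}
Let $p$ be a prime and let $\psi$ be an exact symplectic automorphism of a Liouville domain such that $\psi$ and $\psi^p$ are nondegenerate and have no fixed points on the boundary. For every interval $I$ with generic or infinite endpoints, the equivariant pair-of-pants product $\mathcal P$ induces an isomorphism of $\F_p((u))$-vector spaces
\[
\HF^*(\psi;\F_p)^I\otimes\Lambda_p[u^{-1}]\longrightarrow \HF^*_{\eq}(\psi^p)^{pI}[u^{-1}],\qquad [c]\longmapsto\mathcal P(c^{\otimes p}).
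\]
\end{theorem}

Suppose that $\phi^p$ is Floer trivial. We first apply Theorem \ref{thm:loc} at the prime $p$, and find that the class $1\in H^0(\partial M;\F_p)$ extends to an invertible element of $\HF^0(\phi,+;\F_p)$. This step is modelled on P.~A.~Smith's proof \cite{Sm} of Newman's theorem, which says that a periodic homeomorphism of a connected manifold fixing a nonempty open set is the identity. The invertible element lifts to characteristic zero, so $\HF^0(\phi,+;\F_\ell)\neq0$ for every prime $\ell$. We then apply Theorem \ref{thm:loc} again at each $\ell$, to show that a nonzero element of this group cannot be nilpotent and is therefore invertible.

Section 2 recalls the Floer theory we need, constructs representatives with a distinguished fixed point of least action, and proves Proposition \ref{prop:unit}. Section 3 contains the two localization arguments and the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:finite}. Section 4 proves Theorem \ref{thm:examples} and ends with a remark on what is left open.

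\section{Invertible classes and $\HF(\phi)$}

\subsection{Floer cohomology for compactly supported maps}

The material in this subsection is standard; see \cite{Se15,SZ,Ul}, and \cite{Se08,Ri} for the operations.

Write $\widehat M=M\cup([1,\infty)\times\partial M)$, with radial coordinate $r$. Let $s_0\in(0,\infty]$ be the least period of a closed Reeb orbit on $\partial M$. By \eqref{eq:hyp}, the boundary is connected and $H^1_c(\widehat M;R)=H^1(M,\partial M;R)=0$ for all $R$.

A map is \emph{admissible of slope $s$}, where $0<|s|<s_0$, if it has the form $\psi=\phi'\circ f$, with $\phi'$ a compactly supported symplectomorphism and $f$ the time-one map of a Hamiltonian equal to $sr+\mathrm{const}$ near infinity. We say that $\psi$ represents the class of $\phi'$. It has no fixed points near infinity. A generic perturbation of $\phi'$ makes $\psi$ and its admissible iterates nondegenerate.

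Since $H^1_c(\widehat M;\mathbb R)=0$, the form $\psi^*\lambda-\lambda$ has a primitive. Up to a universal sign, its value at a fixed point $x$ is the action $\mathcal A_\psi(x)$. For nondegenerate $\psi$, the complex $\CF^*(\psi)$ is the free abelian group on the finitely many fixed points. We choose conventions so that the Floer complex of a small Morse function $H$ is its Morse cochain complex, and a critical point $x$ has action $H(x)$. Thus the differential increases action.

Fix a trivialization of a power of the canonical bundle. The phase of $D\phi'$ is a map $\widehat M\to S^1$ equal to $1$ near infinity. It has a unique compactly supported lift to $\mathbb R$, because $H^1_c(\widehat M;\Z)=0$. This grades $\phi'$ in the sense of \cite{Se00}, while $f$ is graded by its isotopy, and these gradings respect composition. The Conley--Zehnder index now gives $\CF^*(\psi)$ a grading by $\Q$, as in \cite{Mc}; it is a grading by $\Z$ when $2c_1(M)=0$. The differential has degree one. Koszul signs are governed by the usual parity of a fixed point, and ``homogeneous'' refers to both degree and parity.

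We use the following properties.

\begin{enumerate}
\item[(F1)] The cohomology of $\CF^*(\psi)\otimes R$ depends only on the class $\phi$ represented by $\psi$ and on the sign of the slope. It is denoted $\HF^*(\phi,\pm;R)$. For $\phi=\id$ one obtains $H^*(M;R)$ and $H^*(M,\partial M;R)$ respectively.

\item[(F2)] Over a field, $\HF^j(\phi^{-1},-)$ is dual to $\HF^{2n-j}(\phi,+)$.

\item[(F3)] There are associative products of degree zero
\[
\HF^*(\phi,+;R)\otimes \HF^*(\chi,\pm;R)\longrightarrow \HF^*(\phi\chi,\pm;R),
\]
with unit $1\in H^0(M;R)$. They are compatible with continuation, conjugation and change of coefficients. If $\psi$, $\psi'$ and $\psi\psi'$ are admissible and nondegenerate, the product counts pseudoholomorphic sections of the flat bundle over a pair of pants with these monodromies. A section with inputs $x,x'$ and output $z$ has energy
\begin{equation}\label{eq:energy}
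\mathcal A_{\psi\psi'}(z)-\mathcal A_\psi(x)-\mathcal A_{\psi'}(x')\geq0,
\end{equation}
with equality only if it is horizontal.

\item[(F4)] There is a long exact sequence, whose middle map we call \emph{restriction},
\[
\cdots\to \HF^j(\phi,-;R)\to \HF^j(\phi,+;R)\to H^j(\partial M;R)\to \HF^{j+1}(\phi,-;R)\to\cdots.
\]
\end{enumerate}

By (F3), the $R$-trivial classes form a normal subgroup of $\Gamma(M)$. If $\phi$ is $R$-trivial, multiplication by an invertible class gives graded isomorphisms
\begin{equation}\label{eq:mult}
\HF^*(\chi,\pm;R)\cong \HF^*(\phi\chi,\pm;R)\qquad\text{for all }\chi\in\Gamma(M).
\end{equation}

\subsection{A fixed point of least action}

We now choose representatives for which the degree zero restriction map can be read from the action filtration. This is what will let Theorem \ref{thm:loc} detect it.

Fix an integer $K\geq2$ and $\epsilon>0$ with $K\epsilon<s_0$. For large $T$, choose a smooth function $h(r)$, vanishing on $M$ and with $|h'|\leq\epsilon$, such that
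\begin{itemize}
\item $h'<0$ on $(1,T)$, and $h'=-\epsilon$ on $[\frac32,T-1]$;
\item $h'>0$ on $(T,\infty)$, and $h'=\epsilon$ on $[T+1,\infty)$;
\item $h''(T)>0$, and the restriction of $h$ to $\{r\leq2\}$ does not depend on $T$.
\end{itemize}
Let $g$ be a Morse function on $\partial M$ with a single local minimum. Let $b(r)$ be a cutoff function supported in $(T-1,T+1)$ and equal to $1$ near $T$. Put $H=h(r)+\eta\, b(r)g$, and let $f$ be the time-one map of $H$.

Let $1\leq k\leq K$. When $\eta=0$, the fixed set of $f^k$ in $\{r>1\}$ is the Morse--Bott component $\{r=T\}$, along which the linearized flow is unipotent. So for sufficiently small $\eta>0$, the fixed points of $f^k$ in $\{r>1\}$ are the critical points of $g$ on $\{r=T\}$. They are nondegenerate, and their degrees are their Morse indices. Let $x_0$ be the minimum.

\begin{definition}
A \emph{model of weight $k$} for $\phi$, where $1\leq k\leq K$, is a nondegenerate map $\psi=\phi'\circ f^k$ such that $\phi'$ represents $\phi$ and is supported in $\{r<2\}$.
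\end{definition}

A model computes $\HF^*(\phi,+)$. Since $f$ preserves $\{r<2\}$, a composite of models is a model, provided it is nondegenerate and the total weight is at most $K$.

The restriction of a model to $\{r\leq2\}$ does not involve $T$ or $\eta$. We may therefore choose finitely many maps $\phi'$ first, and $T$ and $\eta$ afterwards. The actions of the fixed points in $\{r<2\}$ do not depend on $T$, whereas a critical point $x$ on $\{r=T\}$ has action $kH(x)\leq-\epsilon(T-3)$. \emph{We always take $T$ so large that, in each of the finitely many models under discussion, the fixed points on $\{r=T\}$ have smaller action than all the others.} Then $x_0$ is the unique fixed point of least action. Hence, for any field $\F$, taking the coefficient of $x_0$ is a chain map
\[
\rho\colon \CF^*(\psi;\F)\longrightarrow\F ,
\]
which vanishes outside degree zero.

\begin{lemma}\label{lem:rho}
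Let $\psi$ be a model for $\phi$. Then $\rho$ is nonzero on $\HF^0(\psi;\F)$ if and only if the restriction map $\HF^0(\phi,+;\F)\to H^0(\partial M;\F)$ is nonzero.
\end{lemma}

\begin{proof}
The fixed points in $\{r<2\}$ span a subcomplex, for reasons of action. Changing the almost complex structure respects the action filtration, so we may take it to be of contact type near $\{r=2\}$. The integrated maximum principle \cite[Lemma 7.2]{AS} then confines the trajectories between these fixed points to $\{r\leq2\}$. The slope along $\{r=2\}$ is $-k\epsilon$, so the subcomplex computes $\HF^*(\phi,-;\F)$.

For small $\eta$ the quotient is the local Floer complex of the Morse--Bott component, which computes $H^*(\partial M;\F)$; compare \cite{Pz}. Its only generator of degree at most zero is $x_0$. We obtain an exact sequence of the form (F4) in which the degree zero restriction map is $\rho$. Since $H^{-1}(\partial M)=0$, the rank of that map in any such sequence is $\dim \HF^0(\phi,+;\F)-\dim \HF^0(\phi,-;\F)$.
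\end{proof}

\begin{lemma}\label{lem:product}
If $\psi$, $\psi'$ and $\psi\psi'$ are models, then $\rho(cc')=\pm\rho(c)\rho(c')$ for all $c\in \CF^*(\psi;\F)$ and $c'\in \CF^*(\psi';\F)$.
\end{lemma}

\begin{proof}
We have $\mathcal A_{\psi\psi'}(x_0)=\mathcal A_\psi(x_0)+\mathcal A_{\psi'}(x_0)$, and $x_0$ is the unique fixed point of least action for both $\psi$ and $\psi'$. By \eqref{eq:energy}, a section with output $x_0$ has both inputs equal to $x_0$ and has zero energy. It is therefore the constant section at $x_0$.

It remains to see that this section is regular. Its index is zero, since $x_0$ has degree zero in all three complexes. Its linearization is the Cauchy--Riemann operator on the flat symplectic vector bundle with fibre $T_{x_0}\widehat M$. An element of the kernel decays at the ends, so it has zero energy by Stokes' theorem. It is then horizontal, and hence zero. An injective operator of index zero is onto, so the section contributes $\pm1$.
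\end{proof}

\subsection{Restriction to the boundary and the proof of Proposition \ref{prop:unit}}

\begin{lemma}\label{lem:criterion}
For a field $\F$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\phi$ is $\F$-trivial.
\item[(ii)] $\HF^1(\phi,-;\F)=0$ and $\HF^1(\phi^{-1},-;\F)=0$.
\item[(iii)] The degree zero restriction maps for $\phi$ and for $\phi^{-1}$ are both nonzero over $\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) holds, then by \eqref{eq:mult} both groups in (ii) are isomorphic to $H^1(M,\partial M;\F)=0$. By (F4), (ii) implies (iii).

Assume (iii). Choose a model $\psi$ of weight one for $\phi$, and then a generic model $\psi'$ of weight one for $\phi^{-1}$, so that $\psi\psi'$ is nondegenerate. Lemma \ref{lem:rho} provides classes $e\in \HF^0(\psi;\F)$ and $e'\in \HF^0(\psi';\F)$ on which $\rho$ is nonzero. By Lemma \ref{lem:product}, $ee'$ is a nonzero element of $H^0(M;\F)=\F$. After rescaling, $ee'=1$. Then $e'e\in\F$ satisfies $e(e'e)=e$, so $e'e=1$ too.
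\end{proof}

Related criteria are known for surfaces. Seidel \cite{Se02} detects the identity class of a closed surface by a product on Floer homology, and Baldwin, Ni and Sivek \cite{BNS} detect right-veering maps by comparing Floer groups for opposite twistings at the boundary.

\begin{lemma}\label{lem:coeff}
If $\phi$ is $\F_p$-trivial for one prime $p$, then $\HF^0(\phi,+;\Z)$ has positive rank, and $\HF^0(\phi,+;\F_\ell)\neq0$ for every prime $\ell$.
\end{lemma}

\begin{proof}
The Floer complexes are free of finite rank over $\Z$, so for either sign there are exact sequences
\begin{equation}\label{eq:uct}
0\to \HF^j\otimes\F_\ell\to \HF^j(\,\cdot\,;\F_\ell)\to\operatorname{Tor}(\HF^{j+1},\F_\ell)\to0 .
\end{equation}
Condition (ii) of Lemma \ref{lem:criterion} over $\F_p$ therefore implies the same condition over $\Q$. So $\phi$ is $\Q$-trivial and $\HF^0(\phi,+;\Q)\cong\Q$. The last claim follows from \eqref{eq:uct}.
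\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unit}]
A $\Z$-trivial class is Floer trivial by \eqref{eq:mult}.

Suppose that $\phi$ is Floer trivial. By \eqref{eq:uct}, its Floer groups over $\F_\ell$ also agree with those of the identity. Hence
\[
\HF^1(\phi,-;\F_\ell)=0\qquad\text{and}\qquad \HF^{2n-1}(\phi,+;\F_\ell)\cong H_1(M,\partial M;\F_\ell)=0.
\]
By (F2) and Lemma \ref{lem:criterion}, $\phi$ is $\F_\ell$-trivial.

Finally, suppose that $\phi$ is $\F_\ell$-trivial for every $\ell$. Then $\HF^j(\phi,+;\F_\ell)$ is zero for $j=-1$ and one-dimensional for $j=0$. By \eqref{eq:uct}, $\HF^0(\phi,+;\Z)$ is torsion-free of rank at most one, and by Lemma \ref{lem:coeff} its rank is one. A generator $e$ reduces to a nonzero, hence invertible, class modulo each $\ell$. The same holds for a generator $e'$ of $\HF^0(\phi^{-1},+;\Z)$. The integer $ee'\in H^0(M;\Z)$ is thus divisible by no prime. After changing the sign of $e'$ we have $ee'=1$, and $e'e=1$ follows as before.
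\end{proof}

We record what an invertible class implies for the action of $\phi$.

\begin{lemma}\label{lem:action}
A $\Z$-trivial class $\phi$ acts trivially on $H^*(M;\Z)$. On the cohomology level, it acts on the wrapped Fukaya category by a functor isomorphic to the identity.
\end{lemma}

\begin{proof}
Let $e$ be invertible, with inverse $e'$. Multiplication by $a\in H^*(M)$ on $\HF^*(\phi,+)$ is the quantum cap product. It counts Floer trajectories $v\colon\mathbb R^2\to\widehat M$, with $v(s,t)=\psi(v(s,t+1))$, such that $v(0,0)$ lies on a cycle dual to $a$. Moving the marked point from $(0,0)$ to $(0,1)$ gives a chain homotopy between the cap products with $a$ and with $\phi^*a$. Hence $a-\phi^*a=(a-\phi^*a)ee'=0$.

For the second claim we use the closed-open maps, which count sections over a disc with one interior and one boundary puncture. They assign to $x\in \HF^*(\phi,+)$ a morphism $x_L\colon L\to\phi(L)$ for each object $L$. By the usual gluing arguments these morphisms are natural in $L$, the morphism $1_L$ is the identity, and $(xy)_L=x_{\chi(L)}\circ y_L$ for $y\in \HF^*(\chi,+)$. So the morphisms $e_L$ form a natural isomorphism.
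\end{proof}

\section{Existence of an invertible class}

We first recall the features of the constructions in \cite{Se15,SZ} that we need besides Theorem \ref{thm:loc}. The equivariant complex is
\[
\CF_{\eq}^*(\psi^p)=\CF^*(\psi^p;\F_p)\otimes\Lambda_p .
\]
Let $F^i$ be the part of degree at least $i$ in $\Lambda_p$. The equivariant differential is $u$-linear, does not decrease action, and preserves each $F^i$. On each $F^i/F^{i+1}$ it is the Floer differential, up to sign. The projection to $F^0/F^1$ induces the \emph{forgetful map} $\HF^*_{\eq}(\psi^p)\to \HF^*(\psi^p;\F_p)$.

The leading term of $\mathcal P$ is the ordinary product with $p$ inputs. So for a homogeneous cocycle $c$, the forgetful map takes $\mathcal P(c^{\otimes p})$ to $\pm[c]^p$. By the index formula, in our graded setting the equivariant differential has degree one and $\mathcal P$ has degree zero. Each degree involves only finitely many powers of $u$, so the filtration gives the following implication for all $i\geq 0$:
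\begin{equation}\label{eq:conn}
\HF^j(\psi^p;\F_p)=0\ \text{ for } j<D\quad\Longrightarrow\quad H^j(F^i)=0\ \text{ for } j<D+i .
\end{equation}

Here is the first of our two localization arguments.

\begin{proposition}\label{prop:p}
Let $p$ be a prime. If $\phi^p$ is $\F_p$-trivial, then so is $\phi$.
\end{proposition}

\begin{proof}
All coefficients are in $\F_p$. Take $K=p$, and choose a model $\psi$ of weight one for $\phi$ such that $\psi^p$ is nondegenerate. Then $\psi^p$ is a model of weight $p$ for $\phi^p$, and $\mathcal A_{\psi^p}(x_0)=p\mathcal A_\psi(x_0)$. Choose $a$ slightly larger than $\mathcal A_\psi(x_0)$. Then $x_0$ is the only fixed point of $\psi$ with action at most $a$, and the only fixed point of $\psi^p$ with action at most $pa$.

The equivariant complex in the window $(-\infty,pa)$ is $\Lambda_p\, x_0$, which is free of rank two over $\F_p[[u]]$. By Theorem \ref{thm:loc} for $I=(-\infty,a)$, its cohomology has dimension two after inverting $u$. So its differential vanishes, and taking the coefficient of $x_0$ is a filtered chain map
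\[
\rho_{\eq}\colon \CF^*_{\eq}(\psi^p)\longrightarrow\Lambda_p .
\]
Let $\widehat\rho\colon \HF^*_{\eq}(\psi^p)[u^{-1}]\to\Lambda_p[u^{-1}]$ be the induced map of $\F_p((u))$-vector spaces, and let $\rho_\psi\colon \HF^*(\psi)\to\F_p$ be the map induced by $\rho$. The long exact sequences of the action windows give
\begin{align*}
\dim \HF^*(\psi)-\dim \HF^*(\psi)^{(a,\infty)}&=2\rk\rho_\psi-1,\\
\dim \HF^*_{\eq}(\psi^p)[u^{-1}]-\dim \HF^*_{\eq}(\psi^p)^{(pa,\infty)}[u^{-1}]&=2\rk\widehat\rho-2 .
\end{align*}
By Theorem \ref{thm:loc} for $I=\mathbb R$ and $I=(a,\infty)$, the second left-hand side is twice the first. Therefore
\begin{equation}\label{eq:ranks}
\rk\widehat\rho=2\rk\rho_\psi .
\end{equation}

We claim that $\widehat\rho\neq0$. Since $\phi^p$ is $\F_p$-trivial, $\HF^*(\psi^p)\cong H^*(M)$ vanishes in negative degrees and is one-dimensional in degree zero. By Lemmas \ref{lem:criterion} and \ref{lem:rho}, the map $\rho\colon \HF^0(\psi^p)\to\F_p$ is an isomorphism. Let $e\in\HF^0(\psi^p)$ be the class with $\rho(e)=1$.

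The obstruction to lifting $e$ through the forgetful map lies in $H^1(F^1)$. By \eqref{eq:conn} we have $H^1(F^2)=0$, so $H^1(F^1)$ injects into $H^1(F^1/F^2)=\theta\,\HF^0(\psi^p)$. The map $\rho_{\eq}$ takes the latter group isomorphically to $\theta\,\F_p$. By naturality, it takes the obstruction for $e$ to the obstruction to lifting $1\in\F_p$ to a cocycle in $\Lambda_p$, which is zero. Hence $e$ lifts to a class $\tilde e\in \HF^0_{\eq}(\psi^p)$. We have $\rho_{\eq}(\tilde e)=1$, which proves the claim.

By \eqref{eq:ranks}, $\rho_\psi\neq0$. So the degree zero restriction map for $\phi$ is nonzero, by Lemma \ref{lem:rho}. The same argument applies to $\phi^{-1}$, and Lemma \ref{lem:criterion} shows that $\phi$ is $\F_p$-trivial.
\end{proof}

In the second argument the characteristic need not be related to the order of $\phi$.

\begin{proposition}\label{prop:ell}
Let $\ell$ be a prime. Suppose that $\phi^m$ is $\F_\ell$-trivial for some $m\geq1$, and that $\HF^0(\phi,+;\F_\ell)\neq0$. Then $\phi$ is $\F_\ell$-trivial.
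\end{proposition}

\begin{proof}
All coefficients are in $\F_\ell$. By \eqref{eq:mult}, the finite-dimensional graded vector space $\HF^*(\phi^i,+)$ depends only on $i$ modulo $m$. So there is a least degree $D$ in which one of these spaces is nonzero, and $D\leq0$.

Let $y\in \HF^D(\phi^i,+)$ be nonzero and homogeneous. Represent $\phi^i$ by an admissible map $\psi$ of small positive slope, with $\psi$ and $\psi^\ell$ nondegenerate, and represent $y$ by a homogeneous cocycle $c$. By Theorem \ref{thm:loc},
\[
0\neq\mathcal P(c^{\otimes\ell})\in \HF^{\ell D}_{\eq}(\psi^\ell).
\]
By \eqref{eq:conn}, the equivariant cohomology vanishes in degrees less than $D$. Thus $\ell D\geq D$, and so $D=0$. Now \eqref{eq:conn} gives $H^0(F^1)=0$, so the forgetful map is injective in degree zero. It follows that $y^\ell\neq0$.

We have shown that, for every $i$, each nonzero homogeneous class in $\HF^0(\phi^i,+)$ has nonzero $\ell$-th power. Choose such a class $y$ for $i=1$. By induction $y^{\ell^j}\neq0$ for all $j$, and hence $y^m\neq0$. The space $\HF^0(\phi^m,+)$ is spanned by an invertible class, so $y^m$ is invertible. Therefore $y$ is invertible.
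\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:unit}, $\Gamma_0(M)$ is the set of $\Z$-trivial classes, which is a normal subgroup. It suffices to show that the quotient has no element of prime order.

Suppose that $\phi^p\in\Gamma_0(M)$ for a prime $p$. Then $\phi^p$ is $\F_\ell$-trivial for every prime $\ell$. By Proposition \ref{prop:p}, $\phi$ is $\F_p$-trivial. By Lemma \ref{lem:coeff}, $\HF^0(\phi,+;\F_\ell)\neq0$ for every $\ell$. By Proposition \ref{prop:ell}, $\phi$ is $\F_\ell$-trivial for every $\ell$. Proposition \ref{prop:unit} now gives $\phi\in\Gamma_0(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Let $\phi^m=1$ with $m\geq 1$. By Theorem \ref{thm:main} and Proposition \ref{prop:unit}, $\phi$ is $\Z$-trivial, and hence $R$-trivial for all $R$. Everything except the claim about the variation follows from \eqref{eq:mult} and Lemma \ref{lem:action}.

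If $M$ is Weinstein, then $H_j(M)=0$ for $j>n$ and $H_j(M,\partial M)=0$ for $j<n$. So the variation vanishes outside degree $n$. The group $H_n(M)$ is free, and $\phi$ acts trivially on it because it acts trivially on $H^n(M)$. In degree $n$ we therefore have
\[
0=\var(\phi^m)=(1+\phi_*+\dots+\phi_*^{m-1})\var(\phi)=m\var(\phi).
\]
Since $H_n(M)$ is free, $\var(\phi)=0$.
\end{proof}

\section{Existence of torsion classes}

Let $n\geq5$ and $\Gamma=\Gamma(T^*S^n)$, where $S^n$ is the unit round sphere. Let $\sigma_t$ be the unit speed geodesic flow on the complement of the zero section. Choose a smooth function $\vartheta\colon[0,\infty)\to[0,\pi]$ such that $\vartheta(t)=\pi-t$ near $0$, $\vartheta(t)<\pi$ for $t>0$, and $\vartheta(t)=0$ for large $t$. The Dehn twist $\tau$ is given by $\tau(\xi)=\sigma_{\vartheta(|\xi|)}(\xi)$ away from the zero section, and by the antipodal map on it.

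A diffeomorphism $g$ of $S^n$ has a cotangent lift $\hat g$. Conjugation by $\hat g$ preserves the property of having compact support, and defines an action $\gamma\mapsto g\cdot\gamma$ of $\Theta=\pi_0\mathrm{Diff}^+(S^n)$ on $\Gamma$ by automorphisms. The class $g\cdot\tau$ is the Dehn twist along the zero section parametrized by $g$. Gluing two discs along $g$ gives a homotopy sphere $\Sigma_g$, and this identifies $\Theta$ with the finite abelian group of homotopy $(n+1)$-spheres \cite{Ce,KM}. We use the following result, which rests on a theorem of Abouzaid \cite{Ab}.

\begin{theorem}[Dimitroglou Rizell--Evans \cite{DE}]\label{thm:DE}
If $n$ is divisible by four and $\Sigma_g$ does not bound a parallelizable manifold, then $g\cdot\tau\neq\tau$ in $\Gamma$.
\end{theorem}

We will show that the difference $(g\cdot\tau)\tau^{-1}$ always has finite order.

\begin{lemma}\label{lem:ball}
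Suppose that $\beta\in\Gamma$ has a representative supported in a symplectically embedded open ball. Then $\beta$ is fixed by conjugation by any symplectomorphism of $T^*S^n$. In particular, it is central in $\Gamma$ and fixed by $\Theta$.
\end{lemma}

\begin{proof}
Write the representative as $\iota\beta_0\iota^{-1}$, where $\iota$ is the embedding. Conjugating $\beta_0$ by dilations shrinks its support into an arbitrarily small concentric ball without changing $\beta$. Conjugation by a symplectomorphism $\alpha$ replaces $\iota$ by $\alpha\iota$. On a sufficiently small ball, these two embeddings differ by a compactly supported Hamiltonian diffeomorphism, since $T^*S^n$ is connected.
\end{proof}

\begin{proposition}\label{prop:order}
Let $g\in\Theta$ satisfy $g^m=1$, and put $\gamma=(g\cdot\tau)\tau^{-1}$. Then $\gamma^{2m}=1$. If $m$ is odd, then $\gamma^m=1$.
\end{proposition}

\begin{proof}
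We first show that $\beta=(g\cdot\gamma)\gamma^{-1}$ has a representative supported in a ball. Fix $y\in S^n$, and let $U_1$ and $U_2$ be the closed discs of small radius $\delta$ about $-y$ and $y$. The class $g$ can be represented by a compactly supported diffeomorphism of an open disc. Rescaling one such diffeomorphism, in oriented normal coordinates, gives representatives $g_1$ and $g_2$ supported in $U_1$ and $U_2$. The derivatives of $g_i^{\pm1}$ are bounded independently of $\delta$.

Put $a=\hat g_1$ and $b=\tau\hat g_2^{-1}\tau^{-1}$. Then $\hat g_2b$ represents $\gamma$. Since $a$ commutes with $\hat g_2$, the class $\beta$ is represented by
\[
a(\hat g_2b)a^{-1}(\hat g_2b)^{-1}=\hat g_2\,(aba^{-1}b^{-1})\,\hat g_2^{-1}.
\]
So it is enough to show that $aba^{-1}b^{-1}$ is supported in a ball.

The map $a$ preserves $A=T^*U_1$ and is the identity elsewhere. The same holds for $b$ and $B=\tau(T^*U_2)$. Let $C=A\cap B$. We claim that $aba^{-1}b^{-1}$ fixes every point $w$ outside $C\cup a(C)\cup b(C)$. This is clear if $w\notin A\cup B$. If $w\in A$, then $w$ and $a^{-1}(w)$ lie in $A\setminus C$, so both are fixed by $b$, and the claim follows. If $w\in B$, then $w$ and $b^{-1}(w)$ are both fixed by $a$, and it follows again.

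The set $C$ is compact, because $U_1$ and $U_2$ are disjoint and $\tau$ has compact support. As $\delta\to0$ it decreases to $T^*_{-y}S^n\cap\tau(T^*_yS^n)$. For $0\neq\xi\in T_y^*S^n$, the point $\tau(\xi)$ lies over a point at distance $\vartheta(|\xi|)<\pi$ from $y$. So this intersection is the single point
\[
z=(-y,0)=\tau(y,0).
\]
Thus $C$ shrinks to $(-y,0)$, and $\tau^{-1}(C)$ shrinks to $(y,0)$. The maps $\hat g_1$ and $\hat g_2^{-1}$ move base points by at most $2\delta$ and stretch covectors by a bounded factor. Hence $a(C)$ and $b(C)$ also shrink to $z$. For small $\delta$, the commutator is therefore supported in a Darboux ball about $z$.

By Lemma \ref{lem:ball}, $\beta$ is central and $g\cdot\beta=\beta$. From $g\cdot\gamma=\beta\gamma$ and $g\cdot\tau=\gamma\tau$ we obtain by induction
\[
g^k\cdot\gamma=\beta^k\gamma,\qquad g^k\cdot\tau=\beta^{k(k-1)/2}\gamma^k\tau .
\]
Taking $k=m$ gives $\beta^m=1$ and $\gamma^m=\beta^{-m(m-1)/2}$. Both claims follow.
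\end{proof}

The commutator in this proof is of the kind that defines Milnor's plumbing pairing. See \cite{CKS} for a different symplectic use of that pairing.

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Let $n=8$ if $p=2$, and $n=2p^2-6$ if $p$ is odd. In both cases $n$ is divisible by four. By \cite{KM}, the quotient of $\Theta$ by the spheres bounding parallelizable manifolds is the cokernel of the $J$-homomorphism in the stable stem $\pi^s_{n+1}$.

This cokernel has $p$-torsion. For $n=8$ it is $(\Z/2)^2$. For odd $p$, the class $\alpha_1\beta_1\in\pi^s_{2p^2-5}$ has order $p$ \cite{Ra}, while the image of $J$ in this degree has order at most two.

So we can choose $g\in\Theta$, of order a power of $p$, such that $\Sigma_g$ bounds no parallelizable manifold. The class $\gamma=(g\cdot\tau)\tau^{-1}$ is nontrivial by Theorem \ref{thm:DE}, and its order is a power of $p$ by Proposition \ref{prop:order}. A suitable power of $\gamma$ has order $p$.
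\end{proof}

\begin{remark}
Two questions remain open. First, Propositions \ref{prop:p} and \ref{prop:ell} both rely on the grading through \eqref{eq:conn}. We do not know whether Corollary \ref{cor:finite}(b) holds when $c_1(M)$ is not torsion. Second, Theorem \ref{thm:main} places all the torsion of $\Gamma(M)$ inside $\Gamma_0(M)$, but does not describe it. The examples of Theorem \ref{thm:examples} are detected by framed bordism. It would be interesting to know whether a refinement of $\HF(\phi)$ to a stable homotopy type detects them, and whether any torsion escapes such a refinement.
\end{remark}

\end{document}
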